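\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\hx}{\mathsf x}
\newcommand{\hp}{\mathsf p}
\newcommand{\ff}{\mathbf f}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Almost everywhere divergence of spectral partial sums]{Almost everywhere divergence of spectral partial sums on negatively curved surfaces and hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

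\begin{abstract}
Let $M$ be any closed surface of negative curvature, or any closed hyperbolic manifold, and let $S_\lambda f$ be the partial sums of the expansion of $f$ in eigenfunctions of the Laplacian. We prove that there is a continuous function $f$ such that
\[
\limsup_{\lambda\to\infty}|S_\lambda f|=\infty\quad\text{a.e. on } M.
\]
Thus Carleson's theorem fails on every one of these manifolds, in every $L^p$. The divergence is caused by the exponential growth of Jacobi fields. As an application we show that, for $n\ge3$, a smooth compactly supported change in the coefficients of the Hermite operator on $\RR^n$ can make the Bochner-Riesz means of order zero diverge a.e. on an open set.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cL$ be a non-negative selfadjoint operator on an $L^2$ space. Its Bochner-Riesz means of order $\delta\ge 0$ are
\[
S^\delta_\lambda(\cL)=\Big(1-\frac{\cL}{\lambda^2}\Big)_+^\delta ,
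\]
and one would like to know how small $\delta$ can be if $S_\lambda^\delta(\cL)f$ is to converge almost everywhere. For the Laplacian on $\RR^n$ and $f\in L^p$, $2\le p<\infty$, Carbery, Rubio de Francia and Vega \cite{CRV} found the threshold
\[
\delta(p)=\max\Big\{n\Big(\frac12-\frac1p\Big)-\frac12,\,0\Big\}.
\]
For the Hermite operator $H=-\Delta+|x|^2$, Chen, Duong, He, Lee and Yan \cite{CDHLY} showed that the threshold is $\delta(p)/2$. Both thresholds vanish for $2\le p\le 2n/(n-1)$, but both theorems need $\delta>0$.

\subsection*{Summability of order zero}
When $p=2$, any positive order is enough for any $\cL$, by a square function argument which uses only the spectral theorem. The operator matters only at $\delta=0$, that is, for the partial sums
\[
S_\lambda(\cL)=\one_{[0,\lambda^2)}(\cL),\qquad S_*(\cL)f=\sup_{\lambda>0}|S_\lambda(\cL)f| .
\]
On the circle, Carleson \cite{Ca} proved Lusin's conjecture that $S_\lambda f\to f$ a.e. for $f\in L^2$. Muckenhoupt \cite{Mu} deduced the same for Hermite series in one variable. In higher dimensions Lusin's problem is open for the flat Laplacian and for $H$. See \cite{AIN, As, CS} for the problem and for its version for general elliptic operators. Fefferman's counterexample \cite{Fe} concerns rectangular sums, which depend on two parameters, and does not apply here.

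On a closed manifold, the Rademacher-Menshov theorem gives a.e. convergence as soon as $\log(2-\Delta)f\in L^2$. This approach goes back to Meaney \cite{Me}, and Chen, Duong and Yan \cite{CDY} extended it to a large class of selfadjoint operators. Our main result shows that, in negative curvature, some smoothness is indispensable and even continuity is not enough.

\begin{thm}\label{th1}
Let $M$ be a smooth closed surface of negative curvature, or a closed manifold of constant negative curvature and dimension $n\ge2$. Then there is an $f\in C(M)$ such that
\begin{equation}\label{e:div}
\limsup_{\lambda\to\infty}|S_\lambda(-\Delta)f(x)|=\infty\quad\text{for a.e. }x\in M.
\end{equation}
In fact, such functions form a residual subset of $C(M)$.
\end{thm}

We can take $f$ real. Indeed, if $f_1+if_2$ satisfies \eqref{e:div}, then by Fubini's theorem so does $f_1+\alpha f_2$ for a.e. $\alpha\in\RR$.

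The metric in Theorem \ref{th1} is given in advance and is never perturbed. The theorem applies, for example, to every compact arithmetic surface, and to closed hyperbolic $3$-manifolds, which are rigid. The proof uses nothing about individual eigenvalues or eigenfunctions.

Our second result concerns the endpoint left open in \cite{CDHLY}. It shows that the statement for $\delta=0$ is false for an operator which agrees with $H$ outside a ball.

\begin{thm}\label{th2}
Let $n\ge3$. There are a smooth field $a(x)$ of positive definite matrices on $\RR^n$, equal to the identity for $|x|\ge1$, and a non-empty open set $\mathcal O$, such that $\cL=-\operatorname{div}(a\nabla)+|x|^2$ has the following property. For each $2\le p<4$ there is a compactly supported $f\in L^p(\RR^n)$ with
$\limsup_{\lambda\to\infty}|S_\lambda(\cL)f|=\infty$ a.e. on $\mathcal O$.
\end{thm}

We do not settle Lusin's problem for the flat Laplacian or for $H$ itself. Our proof also does not cover variable curvature in dimensions $n\ge3$.

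\subsection*{A model problem}
Near a geodesic along which the curvature is $\mathcal K(t)$, waves of high frequency are governed by the equation $2i\partial_tu=(-\Delta+\mathcal K(t)|z|^2)u$ on $\RR^d$, where $d=n-1$. In our case this is a Hermite operator whose potential has the wrong sign. It is equivalent to the free Schr\"odinger equation with an exponential clock. Accordingly, let $e(x)=e^{2\pi ix}$, let $\widehat\psi(\xi)=\int\psi(x)e(-x\cdot\xi)dx$, and put
\[
\widehat{U_\tau\psi}(\xi)=e^{-i\pi\tau|\xi|^2}\widehat\psi(\xi),\qquad
\mathcal U_\sigma\psi(x)=\tau^{d/4}U_\tau\psi(\tau^{1/2}x),\quad \tau=e^\sigma .
\]
Throughout the paper $K$ is a large integer, and
\[
L=2^{K^2},\qquad m=L^4,\qquad Q=mL,\qquad \Lambda(z)=\min\{|z|^8,K^{10}|z|^2\}.
\]
We call $\phi\in C^1([0,T];\RR)$ \emph{admissible} if $|\phi'|\le L^2/T$.

\begin{prop}\label{prop:model}
Let $d\ge1$ and let $K$ be large. There are arbitrarily large $T$ for which the following holds. There are a number $V>0$, measurable sets $\mathcal E\subset[0,T]$ and $\mathcal G\subset[T/4,3T/4]$ with $|\mathcal E|\le K^{-10}T$ and $|\mathcal G|\ge T/30$, and, for each admissible $\phi$, random functions $\psi^\phi_1,\dots,\psi^\phi_Q$ on $\RR^d$, such that with
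$F_\nu(\sigma,x)=e^{i\nu\phi(\sigma)}\mathcal U_\sigma\psi_\nu^\phi(x)$ we have
\begin{align}
\EE\Big\|\sum_\nu a_\nu\psi^\phi_\nu\Big\|_2^2&\le 2V &&\text{if all }|a_\nu|\le1,\label{m1}\\
\EE\int\Lambda\Big(\sum_\nu F_\nu(\sigma,x)\Big)dx&\le CV &&\text{if }\sigma\in[0,T]\setminus\mathcal E,\label{m2}\\
\EE\,\Big|\Big\{x:\max_{q\le Q}\Big|\sum_{\nu\le q}F_\nu(\sigma,x)\Big|\ge cK\Big\}\Big|&\ge cV &&\text{if }\sigma\in\mathcal G.\label{m3}
\end{align}
Here $C,c>0$ depend only on $d$. The probability space is finite. The $\psi_\nu^\phi$ lie in a fixed bounded subset of a finite dimensional subspace of $\mathscr S(\RR^d)$, and they depend continuously on $\phi\in C([0,T])$.
\end{prop}

So the full sum has size about $1$, while on a set of comparable measure some partial sum has size $K$.

\subsection*{Basic ideas}
A trigonometric polynomial $\sum c_ke(k\theta)$ can have large partial sums if its terms are reordered. We impose such an order by giving the terms slightly different frequencies along a geodesic. The difficulty is that the terms then fall out of phase after a small fraction of the available time. We therefore divide $[0,T]$ into $m$ intervals and use a separate copy of the polynomial for each. The $k$-th term of the $j$-th copy is represented by a translation by $kJ_j$ in phase space.

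We construct a wave on which this translation acts in two ways. In the $j$-th interval it is too small to move the wave, and it multiplies it by a phase $e(k\theta(x))$. This produces the bad polynomial. In the other intervals it moves the wave off its own support. There the terms of the $j$-th copy do not interfere, and they only shift the numbering of the partial sums. The exponential clock makes the passage between these two regimes short. In flat space the clock is $\tau=t$, for $H$ it is $\tau=\tan t$, and the construction gives nothing.

Several ingredients are classical. Divergent rearrangements of trigonometric series are due to Kolmogorov and Zahorski. We use the tree ordering from the work of Ul'yanov, Olevskii and Nikishin on the Haar system (see \cite{KS}), in the manner of Karagulyan \cite{Kar}. Our wave is a many-scale version of the grid states of \cite{GKP}, and it resembles the product states of \cite{AN}. That displacements below the Planck scale can make a state orthogonal to itself was stressed by Zurek \cite{Zu}. We also use Kaufman's method for projections \cite{Kau}, beams along geodesics \cite{Ra}, the lens transform \cite{Ni}, and random superposition as in Stein \cite{St}.

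\subsection*{Organization of the paper}
Section \ref{s2} contains three auxiliary constructions. Proposition \ref{prop:model} is proved in Section \ref{s3}, Theorem \ref{th1} in Section \ref{s4}, and Theorem \ref{th2} in Section \ref{s5}.

Parameters are chosen in the order $K$, $T$, $\lambda$. The constants $C$, $c$, and those in $\lesssim$ and $\sim$, do not depend on any of them unless a subscript says so. We often use
\begin{equation}\label{e:Lam}
\Lambda(z+w)\le2^8\big(\Lambda(z)+K^{10}|w|^2\big),\quad \Lambda(zw)\le(1+|w|^8)\Lambda(z),\quad \Lambda(z)\le K^7|z|^4 .
\end{equation}

\section{Some auxiliary constructions}\label{s2}

\subsection{A rearranged polynomial with flat coefficients}
We shall multiply $m$ copies of the following polynomial, so it is important that its coefficients have exactly the same modulus. Let $\TT=\RR/\ZZ$.

\begin{lem}\label{lem:poly}
There are a finite set $\Gamma\subset\ZZ$, a map $\ell:\Gamma\to\{1,\dots,L\}$ and numbers $c_k$ with $|c_k|=|\Gamma|^{-1/2}$ such that the polynomials $p_l(\theta)=\sum_{\ell(k)=l}c_ke(k\theta)$ on $\TT$ satisfy
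\begin{equation}\label{e:poly}
\int\Lambda\Big(\sum_lp_l\Big)<200,\qquad \Big|\Big\{\max_q\Big|\sum_{l\le q}p_l\Big|>\frac K3\Big\}\Big|>\frac13 .
\end{equation}
\end{lem}

\begin{proof}
Property \eqref{e:poly} makes sense on any torus. It survives multiplication of all the $p_l$ by one unimodular function. It also survives small perturbations in $L^2$, with a tolerance that depends only on the joint distribution of the moduli of the partial sums.

For polynomials in several variables we may substitute $(\theta,A\theta,A^2\theta,\dots)$, with $A$ a large integer. Distinct frequencies remain distinct, and the joint distribution converges to the original one as $A\to\infty$. So \eqref{e:poly} is preserved, and the number of variables is irrelevant.

\emph{Step 1: disjoint spectra.} Consider the $L-1$ words $w\in\{\pm1\}^i$, $0\le i<K^2$, ordered by the value of $\sum_k w_k2^{-k}$. Write $w|k$ for the initial segment of length $k$. Give each word its own variable $\theta_w$, let $r_w=\operatorname{sign}\sin2\pi\theta_w$, and set
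\[
p_w=K^{-1}r_w\prod_{0\le k<i}\frac{1+w_{k+1}r_{w|k}}2 .
\]
Number these functions in order and put $p_L=0$. At almost every point, the non-zero $p_w$ correspond to the proper initial segments of a single word $\epsilon\in\{\pm1\}^{K^2}$. This word is uniformly distributed, and $p_{\epsilon|k}=\epsilon_{k+1}/K$. Hence $\sum\|p_w\|_2^2=1$ and $\int|\sum p_w|^8\le105$.

The value of $\epsilon|k$ is less than $\sum_i\epsilon_i2^{-i}$ exactly when $\epsilon_{k+1}=1$. So some partial sum equals $K^{-1}\#\{k:\epsilon_k=1\}$, which is at least $K/2$ with probability at least $1/2$. Thus \eqref{e:poly} holds.

Now replace each $r_w$ by a Fej\'er mean of high order. A frequency of $p_w$ has a non-zero entry at $w$, and no non-zero entry except at initial segments of $w$. Therefore the spectra are disjoint. Passing to one variable, we obtain polynomials of the required form, with all $c_k\neq0$ and $\sum|c_k|^2$ as close to $1$ as we wish.

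\emph{Step 2: equal moduli.} For $i\in\Gamma$ and small $\epsilon>0$ put
$t_i=i+\epsilon|c_i|^2/\prod_{k\in\Gamma\setminus\{i\}}|k-i|$. Then
\[
\prod_{i\in\Gamma}|k-t_i|=\epsilon|c_k|^2(1+O(\epsilon)),\qquad k\in\Gamma,
\]
as $\epsilon\to0$. Introduce variables $\zeta\in[0,1)^\Gamma$ and replace $e(k\theta)$ by $e\big(k\theta+\frac A2\sum_i(k-t_i)\zeta_i^2\big)$. This shifts $\theta$ by $A|\zeta|^2/2$ and multiplies all the $p_l$ by a common phase. So \eqref{e:poly} and its tolerance are unchanged.

By Fresnel's integral, $\int_0^1e(b\zeta^2/2-j\zeta)d\zeta$ has modulus $|b|^{-1/2}(1+o(1))$ as $|b|\to\infty$, uniformly for $j/b$ in compact subsets of $(0,1)$. By Parseval's identity, such $j$ carry almost all of the $\ell^2$ mass. Hence, for large $A$, almost all the mass of the $k$-th term lies in coefficients of modulus close to $|c_k|\prod_i(A|k-t_i|)^{-1/2}$. Up to a factor $1+O(\epsilon)$ this does not depend on $k$. An arbitrarily small change in $L^2$ therefore gives polynomials whose non-zero coefficients all have the same modulus and have total mass $1$. Their spectra are still separated by the frequency in $\theta$. Finally we return to one variable.
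\end{proof}

\subsection{Choice of scales}
We now choose two step functions $\hx$ and $\hp$, which will tell us which binary digits of the position and of the momentum are free. The arithmetic below serves to give the wave the same height in all $m$ time intervals while keeping it sparse.

Fix distinct primes $q_1,\dots,q_m,q',q''$ larger than $100(m+2)K^{10}$, let $n_0$ be their product, and put
\[
a_j=q'q_j,\qquad b_j=n_0/a_j,\qquad S=5n_0,\qquad \eta=\frac1{100m},\qquad\eta'=\frac{\eta}{n_0}.
\]
In the interval $I_j=[(j-1)S,jS]$, $1\le j\le m$, we place the sets
\begin{align*}
\sB_j&=(j-1)S+n_0+\{0,b_j,\dots,n_0-b_j\}+[0,\eta'],\\
\sA_j&=(j-1)S+3n_0+\{0,a_j,\dots,n_0-a_j\}+\{0,\eta',\dots,1-\eta'\}.
\end{align*}
Since $a_j$ and $b_j$ are coprime, $\sA_j+\sB_j$ consists of $n_0$ non-overlapping unit intervals. Outside the finite set $\sA_j+\partial\sB_j$, each of its points has only one representation. On the other hand, the sets $\sA_i+\sA_j$, $\sB_i+\sB_j$, and $\sA_i+\sB_j$ with $i\ne j$, lie within distance $2$ of $q'\ZZ$, $q''\ZZ$ and $q_i\ZZ$, respectively.

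Let $\sE$ be the set of $s\in[0,mS]$ such that $2s$ lies in some $\sA_j+\partial\sB_j$, or within distance $3$ of $q\ZZ$ for a prime $q\mid n_0$. Let $\sG_j=\frac12(\sA_j+\sB_j)\setminus\sE$. Then $\sE$ is closed, $\sG_j\subset I_j$ is open, and
\begin{equation}\label{e:meas}
|\sE\cap I_j|\le K^{-10}S/10,\qquad|\sG_j|\ge S/11 .
\end{equation}
For $s\in\sG_j$ we write $2s=u_s+v_s$ with $u_s\in\sA_j$ and $v_s$ in the interior of $\sB_j$. Note that $v_s+1<s<u_s-1$.

Let $D(u)=\frac12\operatorname{dist}\big(u,\bigcup_j\sA_j\cup\sB_j\big)$, and put $\hx_0=\frac12-D'$ and $\hp_0=\frac12+D'$. Both equal $\frac12$ on the $\sB_j$. Elsewhere one of them is $1$ and the other is $0$. Choose disjoint bounded open intervals $\tilde\sB_1<\tilde\sA_1<\dots<\tilde\sB_m<\tilde\sA_m$ which contain the $1$-neighbourhoods of $\sB_1,\sA_1,\dots$, and which together contain all the corners of $D$.

In each $\tilde\sB_j$ we raise $\hx_0$ to $1$ on finitely many intervals with rational endpoints, covering a neighbourhood of $\sB_j$ and of the corners in $\tilde\sB_j$. In each $\tilde\sA_j$ we raise $\hp_0$ to $1$ in the same way on a neighbourhood of the corners in $\tilde\sA_j$. Call the new functions $\hx$ and $\hp$, and take them right continuous. Since $|\sB_j|<\eta$, we can choose the intervals so that
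\[
\int_{\tilde\sB_j}(\hx-\hx_0)=\int_{\tilde\sA_j}(\hp-\hp_0)=\eta,\qquad 1\le j\le m .
\]
Then $\hx$ takes the values $0,1$ and $\hp$ takes the values $0,\frac12,1$. The pair $(\hx,\hp)$ equals $(1,0)$ near $-\infty$ and $(0,1)$ near $+\infty$. Moreover,
\begin{gather}
\text{every point has a neighbourhood on which $\hx\equiv1$ or $\hp\equiv1$,}\label{e:cover}\\
\text{$\hx=1$ just to the left, and $\hx=0$ just to the right, of each point of $\sA_j$.}\label{e:peak}
\end{gather}
Define
\[
\Phi(u,v)=\frac{u-v}2+\int_u^\infty\hx+\int_{-\infty}^v\hp-a_0 .
\]
Comparing derivatives, we see that the constant $a_0$ can be chosen so that
\begin{equation}\label{e:Phi}
\Phi(u,v)=D(u)+D(v)+\Big[\eta-\int_{-\infty}^u(\hx-\hx_0)+\int_{-\infty}^v(\hp-\hp_0)\Big].
\end{equation}

\begin{lem}\label{lem:Phi}
Let $s\in[0,mS]\setminus\sE$ and $\Phi_s(u)=\Phi(u,2s-u)$. Then $\Phi_s(u)\ge|u|-C_K$. If $s\notin\bigcup\sG_j$, then $\Phi_s>0$ everywhere. If $s\in\sG_j$, then $\Phi_s(u)>0$ for $u\ne u_s$, and $\Phi_s(u)=|u-u_s|/2$ near $u_s$.
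\end{lem}

\begin{proof}
The bracket in \eqref{e:Phi} is at least $-1/100$, which gives the first claim. Suppose $\Phi(u,v)\le0$ and $u+v=2s$. Then $u$ and $v$ are within $1/50$ of $\bigcup\sA_j\cup\sB_j$. Since $s\notin\sE$, the pair $(u,v)$ lies in $\tilde\sA_j\times\tilde\sB_j$ or in $\tilde\sB_j\times\tilde\sA_j$ for some $j$.

On $\tilde\sB_j\times\tilde\sA_j$ the bracket is non-negative. It is positive when $D(v)=0$, because $\hp_0$ was raised just to the left of such a $v$. So $\Phi>0$ there. On $\tilde\sA_j\times\tilde\sB_j$ the bracket is $\eta-j\eta+(j-1)\eta=0$, so that $\Phi=D(u)+D(v)$. The remaining claims follow.
\end{proof}

\subsection{A wave localized on two Cantor sets}
Let $R=2^N$, where $N$ is a large multiple of a fixed integer depending on $K$. We choose that integer so that each of the finitely many rational exponents below becomes an even integer when multiplied by $N$. Until the end of Section \ref{s3}, $o(1)$ refers to $N\to\infty$ with $K$ fixed. Put
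\begin{gather*}
\mathsf X=\{k\in\ZZ:\hx(k/N)=1\},\\
\mathsf P=\{k\in\ZZ:\hp(k/N)=1\}\cup\{k\in2\ZZ:\hp(k/N)=\tfrac12\},\\
\cX=\Big\{\sum_{k\in\mathsf X}\epsilon_k2^k:\epsilon_k\in\{0,1\}\Big\},\qquad
\cP=\Big\{\sum_{k\in\mathsf P}\epsilon_k2^{-k-1}:\epsilon_k\in\{0,1\}\Big\}.
\end{gather*}
These are finite unions of intervals. Let $\mu$ be normalized Lebesgue measure on $\cX\times\cP$. Under $\mu$ all the digits $\epsilon_k$ are independent and fair.

For $z=(x,p)\in\RR^2$ let $W(z)\psi(y)=e(py-xp/2)\psi(y-x)$, and let $\omega(z,z')=px'-xp'$. Then
\begin{equation}\label{e:weyl}
W(z)W(z')=e\big(\tfrac12\omega(z,z')\big)W(z+z'),\qquad U_\tau W(x,p)=W(x+\tau p,p)U_\tau .
\end{equation}
For a unit vector $\psi\in L^2(\RR)$ we regard $\Psi=(W(z)\psi)_z$ as a unit vector of $L^2(\RR;L^2(\mu))$, and write $|\Psi(y)|$ for the norm in $L^2(\mu)$.

\begin{lem}\label{lem:state}
We can choose $\psi$ so that $\int_{\cX}|\Psi|^2=1-o(1)$ and $\int_{\cP}|\widehat\Psi|^2=1-o(1)$.
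\end{lem}

\begin{proof}
By \eqref{e:cover} there are rationals $t_0<s_1<t_1<\dots<s_r<t_r$ and a small rational $\beta>0$ such that, with $s_0=-\infty$ and $s_{r+1}=\infty$, we have $\hx=1$ within $2\beta$ of each $[s_i,t_i]$ and $\hp=1$ within $2\beta$ of each $[t_i,s_{i+1}]$. We interpret $R^{-\infty}\ZZ$ as $\RR$ and $R^{\infty}\ZZ$ as $\{0\}$. Let $\psi$ be the normalized indicator function of the set of sums $\sum_{i=0}^rX_i$ with $X_i\in R^{s_i}\ZZ\cap[0,R^{t_i})$.

Let $(x,p)$, $X$, $P$ be independent, with laws $\mu$, $|\psi|^2$, $|\widehat\psi|^2$. Then $|\Psi|^2$ and $|\widehat\Psi|^2$ are the densities of $x+X$ and $p+P$. All digits of $x$ between the scales $R^{s_i}$ and $R^{t_i+2\beta}$ are free. So translation by $X_i$ changes the law of $x$ by $o(1)$ in total variation. This proves the first claim.

For $b\in R^{s_i}\ZZ$ we have
\[
\EE\cos2\pi bP=\langle\psi(\cdot-b),\psi\rangle\ge1-|b|R^{-t_i}.
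\]
Average over such $b$ with $|b|\le R^{t_i-\beta}$. The average of $\cos2\pi bP$ is at most $1/2$ when $\operatorname{dist}(P,R^{-s_i}\ZZ)>R^{\beta-t_i}$. So this event has probability $O(R^{-\beta})$.

Outside these events, let $P_i$ be the point of $R^{-s_i}\ZZ$ nearest to $P$. Then $P=\sum_{i=0}^r(P_{i+1}-P_i)$, where the $i$-th term lies in $R^{-s_{i+1}}\ZZ$ and has size at most $2R^{\beta-t_i}$. All digits of $p$ between the scales $R^{-s_{i+1}}$ and $R^{2\beta-t_i}$ are free. We conclude as before.
\end{proof}

Finally we choose the translations $J_j=(\alpha_j,\beta_j)$ by
\[
\alpha_j=R^{\max\sA_{j-1}+1/2},\qquad\beta_j=R^{-\min\sB_{j+1}+1/2},\qquad\alpha_1=\beta_m=0 .
\]
For $\kappa\in\ZZ^m$ we write $J_\kappa=\sum_i\kappa_iJ_i$. If $s\in\sG_j$, then
\begin{equation}\label{e:J}
\begin{gathered}
\alpha_j\le R^{v_s-1},\qquad\beta_j\le R^{-u_s-1},\\
\alpha_i\ge R^{u_s+1/2}\ \ (i>j),\qquad\beta_i\ge R^{-v_s+1/2}\ \ (i<j).
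\end{gathered}
\end{equation}
Note that $\hx=0$ near $\max\sA_{j-1}+\frac12$ and $\hp=0$ near $\min\sB_{j+1}-\frac12$. So each non-zero $\alpha_j$ sits in a long gap between the digits of $\cX$, and each non-zero $\beta_j$ in a long gap between the digits of $\cP$.

\section{Proof of Proposition \ref{prop:model}}\label{s3}

\subsection{The wave at a typical time}
For $\tau=R^{2s}$ we put
\[
\pi(x,p)=x+\tau p,\qquad g=|U_\tau\Psi|^2,\qquad\cV=R^{a_0}\tau^{1/2}.
\]
By \eqref{e:weyl}, $g=(\pi_*\mu)*|U_\tau\psi|^2$. Let $\Gamma^{(j)}$ be the set of $\kappa\in\ZZ^m$ with $\kappa_j=0$ and $\kappa_i\in\Gamma$ for $i\ne j$.

\begin{lem}\label{lem:wave}
The following hold uniformly for $s\in[0,mS]\setminus\sE$ outside a set of measure $o(1)$.

{\rm(i)} If $s\notin\bigcup\sG_j$, then $\|g\|_2^2=o(1/\cV)$.

{\rm(ii)} If $s\in\sG_j$, there are a set $\Omega\subset\RR$ and a measurable $\theta:\Omega\to\RR$ such that $|\Omega|\le C\cV$, $g\le C/\cV$ on $\Omega$, the sets $\Omega+\pi J_\kappa$, $\kappa\in\Gamma^{(j)}$, are pairwise disjoint, and
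\begin{equation}\label{e:phase}
\big\|U_\tau W(kJ_j)\Psi-e(k\theta)\one_\Omega U_\tau\Psi\big\|_2=o(1),\qquad k\in\Gamma\cup\{0\}.
\end{equation}
\end{lem}

\begin{proof}
Fix an integer $h$, and in this proof let $s=h/(2N)$. It suffices to prove the claims for all but a fraction $o(1)$ of the $\tau\in[2^h,2^{h+1}]$, uniformly for $s$ in a compact subset of $\sG_j$ or of $[0,mS]\setminus(\sE\cup\bigcup\sG_j)$. We write $\operatorname{av}$ for the average over these $\tau$, and use the norm $|(x,p)|=\max\{|x|,2^h|p|\}$.

A \emph{$k$-cell} is a dyadic rectangle of size $2^k\times2^{k-h}$. Each $k$-cell has $\mu$-measure $0$ or $1/\mathfrak n(k)$, where
\[
\log_2\mathfrak n(k)=\#\{i\in\mathsf X:i\ge k\}+\#\{i\in\mathsf P:i<h-k\}.
\]
By the definition of $\Phi$, with absolute constants,
\begin{equation}\label{e:count}
2^k\mathfrak n(k)\sim\cV R^{\Phi_s(k/N)} .
\end{equation}
We use two standard estimates for projections:
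\begin{equation}\label{e:kauf}
\operatorname{av}\one_{\{|\pi w|\le r\}}\lesssim\frac r{|w|},\qquad
\operatorname{av}\int_{|\xi|\sim2^{-k}}|\widehat{\pi_*\mu}(\xi)|^2d\xi\lesssim\frac1{2^k\mathfrak n(k)} .
\end{equation}
The first is elementary. For the second, rescale so that $h=0$ and recall that $\widehat{\pi_*\mu}(\xi)=\widehat\mu(\xi,\tau\xi)$. The left side is then at most a constant times
\[
2^k\int_{|\zeta|\lesssim2^{-k}}|\widehat\mu(\zeta)|^2d\zeta\lesssim2^{-k}(\mu\times\mu)\{|z-z'|\le2^k\}\lesssim\frac1{2^k\mathfrak n(k)} .
\]
Summing in $k$ and using \eqref{e:count} and Lemma \ref{lem:Phi}, we obtain (i), because $\|g\|_2\le\|\pi_*\mu\|_2$.

Now let $s\in\sG_j$. Put $k_0=Nu_s$, $\rho=2^{k_0}$ and $N'=\lfloor\sqrt N\rfloor$. The $k_0$-cells have size $R^{u_s}\times R^{-v_s}$. By \eqref{e:count} and Lemma \ref{lem:Phi},
\begin{equation}\label{e:sum}
\sum_k\frac1{2^k\mathfrak n(k)}\sim\frac1{\rho\,\mathfrak n(k_0)}\sim\frac1\cV,\qquad
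\sum_{|k-k_0|\ge N'/2}\frac1{2^k\mathfrak n(k)}=o\Big(\frac1\cV\Big).
\end{equation}

\emph{Step 1: separation.} Let $\mathcal B$ consist of the $k_0$-cells of positive $\mu$-measure and their neighbours. Let $z_B$ be the centre of $B\in\mathcal B$. Then $\#\mathcal B\le9\mathfrak n(k_0)$, and for $k\ge k_0$ a ball of radius $2^k$ contains $O(\mathfrak n(k_0)/\mathfrak n(k))$ centres. We call $B$ \emph{bad} if there are $B'\in\mathcal B$ and $\kappa,\kappa'\in\Gamma^{(j)}$, possibly equal, such that $w=z_B-z_{B'}+J_\kappa-J_{\kappa'}$ satisfies
\[
|w|\ge2^{N'}\rho\quad\text{and}\quad|\pi w|\le10\rho .
\]
Otherwise $B$ is \emph{good}. By \eqref{e:kauf} and \eqref{e:sum}, a given $B$ is bad for a fraction of the $\tau$ which is at most
\[
C_K\sum_{k\ge k_0+N'}\frac\rho{2^k}\,\frac{\mathfrak n(k_0)}{\mathfrak n(k)}=o(1).
\]
So we may assume that there are only $o(\mathfrak n(k_0))$ bad cells. Let $\Omega_0$ be the union of the intervals $[\pi z_B-5\rho,\pi z_B+5\rho]$ over the good cells. Then $|\Omega_0|\le C\cV$.

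If $\kappa\ne\kappa'$, the condition $|w|\ge2^{N'}\rho$ is automatic. Indeed, suppose $\kappa_i\neq\kappa_i'$ with $i>j$. Since $\alpha_i$ sits in a gap of the digits, the first coordinate of $w$ equals $(\kappa_i-\kappa_i'+o(1))\alpha_i$ modulo $2^{N'}\alpha_i$. So $|w|\ge\alpha_i/2\ge R^{1/2}\rho/2$ by \eqref{e:J}. If $i<j$, the second coordinate gives $|w|\ge2^h\beta_i/2\ge R^{1/2}\rho/2$ in the same way. It follows that the sets $\Omega_0+\pi J_\kappa$, $\kappa\in\Gamma^{(j)}$, are disjoint.

\emph{Step 2: the translation by $J_j$ is a phase.} Fix $\varphi_0\in C_c^\infty(-1,1)$ with $\|\varphi_0\|_2=1$, and let $\varphi=\tau^{-1/4}(U_{-1}\varphi_0)(\tau^{-1/2}\,\cdot)$. Then $U_\tau W(z)\varphi$ is supported within $\tau^{1/2}$ of $\pi z$. The wave packet transform
\[
\mathcal TF(z)=\int F(y)\,\overline{W(z)\varphi(y)}\,dy
\]
satisfies $\|\mathcal TF\|_{L^2(\RR^2)}=\|F\|_2\|\varphi\|_2$, and this identity holds for any window $\varphi$.

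The probability density $|\mathcal T\Psi|^2$ equals $\mu*|\mathcal T\psi|^2$, so it gives mass $O(1/\mathfrak n(k_0))$ to each $k_0$-cell. Its marginals are $|\Psi|^2$ and $|\widehat\Psi|^2$, convolved with fixed densities dilated to the scales $\tau^{1/2}$ and $\tau^{-1/2}$. These scales are $o(1)$ times the sides of a $k_0$-cell. By Lemma \ref{lem:state}, the good cells therefore carry mass $1-o(1)$.

Put $u_B=U_\tau\mathcal T^*(\one_B\mathcal T\Psi)$. Then $u_B$ is supported within $5\rho$ of $\pi z_B$, and $\sum\|u_B\|_2^2\le1$. By \eqref{e:weyl}, $\mathcal T[W(kJ_j)\Psi](z)$ is $e(k\omega(J_j,z))$ times the transform of $\Psi$ with the window $W(-kJ_j)\varphi$. By \eqref{e:J},
\[
\|W(-kJ_j)\varphi-\varphi\|_2=o(1),\qquad|\omega(J_j,w)|\le2R^{-1}|w|/\rho .
\]
Consequently, in $L^2$,
\begin{equation}\label{e:packets}
U_\tau W(kJ_j)\Psi=\sum_{B\text{ good}}e(k\omega(J_j,z_B))u_B+o(1).
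\end{equation}
For $y\in\Omega_0$ take the first good cell $B(y)$ with $|y-\pi z_{B(y)}|\le5\rho$, and set $\theta(y)=\omega(J_j,z_{B(y)})$. Every good $B$ with $y\in\operatorname{supp}u_B$ has $|z_B-z_{B(y)}|<2^{N'}\rho$, and there are $O(4^{N'})$ such cells. Replacing $\omega(J_j,z_B)$ by $\theta(y)$ in \eqref{e:packets} thus costs $O_K(4^{N'}R^{-1})=o(1)$ in $L^2$. Comparing with the case $k=0$, we obtain \eqref{e:phase} with $\Omega_0$ in place of $\Omega$.

\emph{Step 3: the height of the wave.} Let $r=2^{-N'}\rho$ and $\chi_r=(2r)^{-1}\one_{[-r,r]}$. Since $|1-\widehat{\chi_r}(\xi)|\lesssim\min\{1,r|\xi|\}$, it follows from \eqref{e:kauf} and \eqref{e:sum} that
\[
\operatorname{av}\|\pi_*\mu-(\pi_*\mu)*\chi_r\|_2^2=o(1/\cV).
\]
Both functions are supported in a set of measure $O(\cV)$. So we may assume that they are $o(1)$ apart in $L^1$. Let $\mu'$ be the restriction of $\mu$ to the good cells. Then $\mu-\mu'$ has mass $o(1)$.

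Fix $y$, and consider the points $(x,p)\in\cX\times\cP$ which lie in good cells and satisfy $|x+\tau p-y|\le r$. They are within $2^{N'+1}\rho$ of each other. By \eqref{e:peak}, $\mathsf X$ misses $[k_0,k_0+2N']$, so their first coordinates lie in one interval of length $\rho$. Hence $\tau p$ lies in an interval of length $3\rho$, and the points lie in $O(1)$ cells. Again by \eqref{e:peak}, $\mathsf X$ contains all integers in $[k_0-N',k_0)$. Thus in each cell, for fixed $p$, the condition on $x$ has probability $O(2^{-N'})$. We conclude that
\[
(\pi_*\mu')*\chi_r(y)\lesssim\frac{2^{-N'}}{r\,\mathfrak n(k_0)}\sim\frac1\cV .
\]
Convolving with $|U_\tau\psi|^2$, we get $g=g'+g''$ with $0\le g'\le C/\cV$ and $\|g''\|_1=o(1)$. Hence the integral of $g$ over $\{g>2C/\cV\}$ is $o(1)$. We take $\Omega=\Omega_0\cap\{g\le2C/\cV\}$.
\end{proof}

\subsection{Completion of the proof}
Set $T=2mS\log R$ and $\sigma=2s\log R$, so that $\tau=e^\sigma$ and $I_j$ corresponds to $[(j-1)T/m,jT/m]$. Let $\mathcal E$ correspond to the union of $\sE$ and the exceptional set of Lemma \ref{lem:wave}. Let $\mathcal G$ be the part of $[T/4,3T/4]\setminus\mathcal E$ which corresponds to $\bigcup\sG_j$. By \eqref{e:meas} these sets have the required measures. Put
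\[
V=|\Gamma|^{m-1}R^{a_0d}.
\]
Expand $\Psi(x_1)\otimes\dots\otimes\Psi(x_d)$ in an orthonormal basis of $L^2(\mu)^{\otimes d}$, with components $\Psi_i(x)$. Let $\gamma=V^{1/2}\sum_i\xi_i\Psi_i$, where the $\xi_i$ are independent standard complex Gaussians. Then $\EE\|\gamma\|_2^2=V$, and $U_\tau\gamma(y)$ is Gaussian with variance $V\prod_ig(y_i)$. Let $\vartheta$ be uniform on $\TT^m$ and independent of $\gamma$. With $W$ acting in the first variable, we define
\[
\psi^\phi_\nu=\sum_{\substack{\kappa\in\Gamma^m\\ \ell(\kappa_1)+\dots+\ell(\kappa_m)=\nu}}\Big(\prod_{i=1}^mc_{\kappa_i}\,e^{-\sqrt{-1}\,\ell(\kappa_i)\phi(iT/m)}\Big)\,e(\kappa\cdot\vartheta)\,W(J_\kappa)\gamma .
\]
Orthogonality in $\vartheta$ gives \eqref{m1}, with $V$ in place of $2V$.

Let $\sigma\notin\mathcal E$. We use the variable $y=\tau^{1/2}x$, so that $dx=\tau^{-d/2}dy$. If $s\notin\bigcup\sG_j$, then by \eqref{e:Lam} and Lemma \ref{lem:wave}(i) the left side of \eqref{m2} is at most
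\[
C_K\tau^{-d/2}\big(\cV^2\|g\|_2^2\big)^d=o(V).
\]

Now let $s\in\sG_j$. Split $\kappa\in\Gamma^m$ into $k=\kappa_j$ and $\kappa'\in\Gamma^{(j)}$. By \eqref{e:weyl}, $W(J_\kappa)=e(k\theta_{\kappa'})W(J_{\kappa'})W(kJ_j)$ for a real $\theta_{\kappa'}$ independent of $k$. We apply \eqref{e:phase} in the first variable, and its case $k=0$ in the others. This gives functions $\tilde F_\nu$ with
\[
\sum_\nu\EE\int|F_\nu-\tilde F_\nu|^2dx=o(V),
\]
uniformly in $\phi$, which have the following form. They vanish outside the $|\Gamma|^{m-1}$ disjoint sets $\Omega^d+(\pi J_{\kappa'},0,\dots,0)$. At the point $y+(\pi J_{\kappa'},0,\dots,0)$, $y\in\Omega^d$, we have
\begin{equation}\label{e:form}
\Big|\sum_{\nu\le q}\tilde F_\nu\Big|=|\mathcal Z(y)|\,\Big|\sum_{l\le q-\nu'}e^{il(\phi(\sigma)-\phi(jT/m))}\,p_l\big(\vartheta_j+\theta(y_1)+\theta_{\kappa'}\big)\Big| .
\end{equation}
Here $\nu'=\sum_{i\ne j}\ell(\kappa_i)$, so $0\le\nu'\le Q-L$. The factor $\mathcal Z(y)=|\Gamma|^{(1-m)/2}\tau^{d/4}U_\tau\gamma(y)$ is Gaussian, is independent of $\vartheta$, and has variance $\prod_i\cV g(y_i)\le C$.

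The disjoint sets have total $dx$-measure at most $C|\Gamma|^{m-1}\cV^d\tau^{-d/2}=CV$. Since $\int_\Omega g\ge1/2$, $|\Omega|\le C\cV$ and $g\le C/\cV$ on $\Omega$, we have $\cV g\ge c$ on a subset of $\Omega$ of measure at least $c\cV$. So the variance of $\mathcal Z$ is at least $c$ on a set of $dx$-measure at least $cV$.

As $\phi$ is admissible, the exponentials in \eqref{e:form} are within $L^3/m=L^{-1}$ of $1$. Replacing them by $1$ changes every partial sum by at most $L^{-1}\sum_l|p_l|$, whose $L^2(\TT)$ norm is at most $L^{-1/2}$. The argument of $p_l$ is uniformly distributed on $\TT$. Hence \eqref{e:poly} and \eqref{e:Lam} give \eqref{m2} and \eqref{m3} for the $\tilde F_\nu$. For large $N$ they follow for the $F_\nu$, by \eqref{e:Lam} and Chebyshev's inequality.

Finally, we approximate each of the finitely many random functions $e(\kappa\cdot\vartheta)W(J_\kappa)\gamma$ in mean square by one which takes finitely many values, all in $\mathscr S(\RR^d)$. Since $\mathcal U_\sigma$ is unitary, the resulting errors are arbitrarily small, uniformly in $\sigma$ and $\phi$. They are absorbed in the same way. This proves Proposition \ref{prop:model}. \qed

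\section{Proof of Theorem \ref{th1}}\label{s4}

Fix $K$, and take $T$ and $V$ from Proposition \ref{prop:model} with $d=n-1$. From now on $o(1)$ refers to $\lambda\to\infty$. We put
\[
\lambda_\nu=\lambda+\nu L/T,\qquad\upsilon=\lambda^{-d/2}TV .
\]

\subsection{Quasimodes along a random geodesic}
Let $\mathcal F$ be the orthonormal frame bundle of $M$, with normalized Liouville measure. For a frame $\ff=(e_0,\dots,e_d)$, let $G_t\ff$ be its parallel transport for time $t$ along the geodesic with velocity $e_0$. For $y\in\RR^d$, let $G_{t,y}\ff$ be the transport of $G_t\ff$ for unit time along the geodesic with velocity $\sum_{i\ge1}y_ie_i(t)$. Each map $G_{t,y}$ preserves the measure on $\mathcal F$. The base point $\Theta_\ff(t,y)$ of $G_{t,y}\ff$ defines Fermi coordinates.

By our assumption on $M$, all planes containing $e_0(t)$ have the same curvature $\mathcal K(t)<0$. Hence in these coordinates
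\begin{equation}\label{e:fermi}
g^{00}=1+\mathcal K(t)|y|^2+O(|y|^3),\qquad g^{0i}=O(|y|^2),\qquad g^{ij}=\delta_{ij}+O(|y|^2).
\end{equation}
In negative curvature the Riccati equation has unstable and stable solutions (see \cite{Eb}). These are continuous functions $r_+>0>r_-$ on $\mathcal F$ such that $Y_\pm(t)=\exp\int_0^tr_\pm(G_{t'}\ff)dt'$ solve $Y''+\mathcal KY=0$. Put $r=r_+-r_-\sim1$ and
\[
\sigma(t)=\sigma_\ff(t)=\int_0^tr(G_{t'}\ff)dt',\qquad\tau=e^{\sigma}=\frac{Y_+}{Y_-},\qquad Y=\Big(\frac{2\pi}{r(\ff)}\Big)^{1/2}Y_- .
\]
The Wronskian is constant, so $\tau'=2\pi Y^{-2}$. In particular, $\varkappa:=(\tau Y^2)^{-1/2}\sim1$.

Define $\phi$ by $\phi(\sigma(t))=Lt/T$. It is admissible for large $K$, and it depends continuously on $\ff$. Direct differentiation shows that the lens transforms
\[
u_\nu(t,z)=Y^{-d/2}e^{iY'|z|^2/(2Y)}\,U_{\tau(t)}\psi^\phi_\nu(z/Y)
\]
solve $2i\partial_tu_\nu=(-\Delta+\mathcal K(t)|z|^2)u_\nu$. Also,
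\begin{equation}\label{e:lens}
e^{i\nu Lt/T}u_\nu(t,z)=e^{iY'|z|^2/(2Y)}\varkappa^{d/2}F_\nu(\sigma(t),\varkappa z).
\end{equation}
Choose cutoffs with values in $[0,1]$: $\chi\in C_c^\infty(0,1)$ equal to $1$ on $[1/4,3/4]$, and $\chi_0\in C_c^\infty(\{|y|<1\})$ equal to $1$ near $0$. On the tube $\{0\le\sigma(t)\le T,\ |y|\le\lambda^{-1/3}\}$ consider
\[
\tilde w_\nu(t,y)=e^{i\lambda_\nu t}\chi(\sigma(t)/T)\chi_0(\lambda^{1/3}y)\,u_\nu(t,\lambda^{1/2}y).
\]
By \eqref{e:fermi} and the equation for $u_\nu$, the terms of order $\lambda^2$ and $\lambda$ in $(\Delta+\lambda_\nu^2)\tilde w_\nu$ cancel, except for the one in which $\chi$ is differentiated. Thus, with $z=\lambda^{1/2}y$,
\begin{equation}\label{e:quasi}
|(\Delta+\lambda_\nu^2)\tilde w_\nu|\le C\lambda T^{-1}|u_\nu(t,z)|+C_{K,T}\,\lambda^{1/2}(1+|z|)^{-n}.
\end{equation}

For large $\lambda$, the map $\Theta_\ff$ is a local diffeomorphism on the tube, with Jacobian $1+o(1)$ and multiplicity $O(T)$. Let $w_\nu\in C^\infty(M)$ be obtained by summing $\tilde w_\nu$ over preimages. We now choose $\ff$ at random, independently of the randomness in Proposition \ref{prop:model}.

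Call a point of $M$ \emph{multiple} if it has more than one preimage in the tube. For almost every $\ff$ the geodesic is not closed, so our segment has finitely many self-intersections. As $\lambda\to\infty$, the times $t$ at which multiple points occur shrink to a finite set. By dominated convergence, the multiple points contribute $o(\lambda^{-d/2})$ to the expectation of each integral over $M$ below. In particular, \eqref{m1} and \eqref{e:quasi} give, for large $\lambda$,
\begin{equation}\label{e:w1}
\EE\sum_\nu\|w_\nu\|_2^2\le C\upsilon,\qquad\EE\sum_\nu\|(\Delta+\lambda_\nu^2)w_\nu\|_2^2\le C\lambda^2T^{-2}\upsilon .
\end{equation}
Let $w=\sum_\nu w_\nu$. Let $w^\circ$ equal $0$ at the multiple points and $w$ elsewhere. Then $\EE\|w-w^\circ\|_2^2=o(\upsilon)$.

\begin{lem}\label{lem:equi}
For large $\lambda$ and a.e. $x\in M$,
\begin{equation}\label{e:w2}
\EE|w^\circ(x)|^2+\EE\Lambda(w^\circ(x))\le C\upsilon .
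\end{equation}
For $x$ outside a set of measure $o(1)$,
\begin{equation}\label{e:w3}
\PP\Big(\max_q\Big|\sum_{\nu\le q}w_\nu(x)\Big|\ge cK\Big)\ge c\upsilon .
\end{equation}
\end{lem}

\begin{proof}
Let $Z(\ff,t,z)\ge0$ be continuous, uniformly rapidly decreasing in $z$, and zero unless $0\le\sigma_\ff(t)\le T$. Put
\[
Z_\lambda(x)=\lambda^{d/2}\int_{\mathcal F}\ \sum_{\Theta_\ff(t,y)=x}Z(\ff,t,\lambda^{1/2}y)\,d\ff,
\]
where the sum is over the tube. Integrate against a test function on $M$, and for fixed $(t,y)$ substitute $\ff'=G_{t,y}\ff$. This shows that, for a.e. $x$,
\[
Z_\lambda(x)=\frac{1+o(1)}{|M|}\int_{\mathcal F_x}\iint_{|z|\le\lambda^{1/6}}Z\big(G_{t,\lambda^{-1/2}z}^{-1}\ff',t,z\big)\,dz\,dt\,d\ff',
\]
where the fibre $\mathcal F_x$ has total mass $1$. The right side converges uniformly to the same expression with $G_{-t}\ff'$ as the first argument. The function $t\mapsto\sigma_{G_{-t}\ff'}(t)$ has derivative $r(G_{-t}\ff')\sim1$. Therefore, if
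\[
Z_1(\sigma_\ff(t))\le\int Z(\ff,t,z)\,dz\le Z_2(\sigma_\ff(t))\quad\text{for all }\ff,t,
\]
then $c\int_0^TZ_1-o(1)\le Z_\lambda\le C\int_0^TZ_2+o(1)$ a.e.

Write $\Sigma_q=\chi(\sigma/T)\sum_{\nu\le q}e^{i\nu Lt/T}u_\nu$, and let $\EE_\ff$ denote expectation with $\ff$ fixed. First take $Z=\EE_\ff\big(|\Sigma_Q|^2+\Lambda(\Sigma_Q)\big)$. By \eqref{e:lens}, \eqref{m1} and \eqref{m2}, we can use $Z_2=CV(1+K^{10}\one_{\mathcal E})$. This gives \eqref{e:w2}.

Next take $Z=\EE_\ff\,\beta(\max_q|\Sigma_q|)$, where $\beta$ is continuous, $\one_{[2c_1K,\infty)}\le\beta\le\one_{[c_1K,\infty)}$, and $c_1$ is small. By \eqref{m3} we can use $Z_1=cV\one_{\mathcal G}$, so $Z_\lambda\ge cTV$. This $Z$ has compact support in $z$, so the cutoff $\chi_0$ plays no role. The part of $Z_\lambda$ which comes from multiple points is $o(1)$ in $L^1(M)$. The rest is at most $\lambda^{d/2}$ times the probability in \eqref{e:w3}. This proves \eqref{e:w3}.
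\end{proof}

\subsection{Filling the manifold}

\begin{prop}\label{prop:fill}
For all large $\lambda$ there are $f_1,\dots,f_Q\in C^\infty(M)$ and $f^\flat\in C(M)$ such that
\begin{gather}
\sum_\nu\|f_\nu\|_2^2\le K,\qquad\sum_\nu\|(\Delta+\lambda_\nu^2)f_\nu\|_2^2\le K\lambda^2T^{-2},\label{f1}\\
\|f^\flat\|_\infty\le K^{1/2},\qquad\Big\|f^\flat-\sum_\nu f_\nu\Big\|_2\le CK^{-5/4},\label{f2}\\
\max_q\Big|\sum_{\nu\le q}f_\nu\Big|\ge cK\quad\text{outside a set of measure }CK^{-1/16}.\label{f3}
\end{gather}
\end{prop}

\begin{proof}
Take $I=\lfloor K^{1/8}/\upsilon\rfloor$ independent copies $(w^i_\nu)_\nu$ and independent random signs $\epsilon_i$, and put $f_\nu=\sum_i\epsilon_iw_\nu^i$. By Markov's inequality it suffices to prove each estimate in expectation. For \eqref{f1} this follows from \eqref{e:w1}, with $CK^{1/8}$ in place of $K$.

For \eqref{f2}, let $w'=w^\circ\one_{\{|w^\circ|^6\le K^{10}\}}$. By \eqref{e:w2},
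\[
\EE|w'(x)|^2+\EE|w'(x)|^8\le C\upsilon,\qquad\EE\|w-w'\|_2^2\le CK^{-10}\upsilon .
\]
Let $f'=\sum_i\epsilon_i(w')^i$. Then $\EE\|f'-\sum f_\nu\|_2^2\le CK^{-9}$. Rosenthal's inequality for sums of independent symmetric variables gives
\[
\EE|f'(x)|^8\lesssim\big(I\,\EE|w'(x)|^2\big)^4+I\,\EE|w'(x)|^8\lesssim K^{1/2}.
\]
Hence the part of $f'$ where $|f'|>K^{1/2}$ has expected squared norm $O(K^{-5/2})$. We discard that part, and approximate the rest in $L^2$ by a continuous function $f^\flat$ with the same bound.

For \eqref{f3} we use Kleitman's theorem (\cite{Kl}, \cite[\S4]{Bo}): if $v_1,\dots,v_k$ are vectors of norm at least $1$ in a normed space, then $\sum\epsilon_iv_i$ lies in a given open ball of radius $1$ with probability $O(k^{-1/2})$. We give $\mathbb C^Q$ the norm $\max_q|\sum_{\nu\le q}a_\nu|$. Let $x$ satisfy \eqref{e:w3}. With probability $1-O(K^{-1/8})$, at least $cK^{1/8}$ of the vectors $(w^i_\nu(x))_\nu$ have norm at least $cK$. Condition on everything except the signs of those vectors. We find that $(f_\nu(x))_\nu$ has norm at least $cK$ with probability $1-O(K^{-1/16})$. Integration in $x$ completes the proof.
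\end{proof}

\subsection{From quasimodes to partial sums}

\begin{lem}\label{lem:spec}
Let $\cL$ be selfadjoint on an $L^2$ space, and let $E_1,\dots,E_Q$ be real with $E_{\nu+1}-E_\nu\ge\mathsf g>0$. Put $\Pi_q=\one_{(-\infty,E_q+\mathsf g/2)}(\cL)$. Then, for $f\in L^2$ and $f_\nu$ in the domain of $\cL$,
\[
\Big\|\max_q\Big|\Pi_qf-\sum_{\nu\le q}f_\nu\Big|\Big\|_2\le C\log Q\,\Big[\Big\|f-\sum_\nu f_\nu\Big\|_2+\frac1{\mathsf g}\Big(\sum_\nu\|(\cL-E_\nu)f_\nu\|_2^2\Big)^{1/2}\Big].
\]
\end{lem}

\begin{proof}
The Rademacher-Menshov inequality \cite{KS} gives $\|\max_q|\Pi_qf|\|_2\le C\log Q\,\|f\|_2$. So we may assume that $f=\sum f_\nu$. Then
\[
\Pi_qf-\sum_{\nu\le q}f_\nu=\sum_{\nu>q}\Pi_qf_\nu-\sum_{\nu\le q}(1-\Pi_q)f_\nu .
\]
By the spectral theorem, this has norm at most $\sum_\nu(\mathsf g|\nu-q-\frac12|)^{-1}\|(\cL-E_\nu)f_\nu\|_2$. We bound the maximum in $q$ by the $\ell^2$ norm and apply Young's inequality.
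\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Apply Lemma \ref{lem:spec} with $\cL=-\Delta$, $f=f^\flat$, $E_\nu=\lambda_\nu^2$ and $\mathsf g=2\lambda L/T$. Since $\log Q\le5K^2$, the right side is at most $CK^2(K^{-5/4}+K^{1/2}/L)\le CK^{3/4}$. By \eqref{f3} and Chebyshev's inequality, the continuous function $b_K=K^{-3/4}f^\flat$ satisfies
\[
\|b_K\|_\infty\le K^{-1/4},\qquad S_*b_K\ge cK^{1/4}\ \text{ outside a set of measure }CK^{-1/16}.
\]
For $k\ge1$ let $\mathscr O_k$ be the set of $f\in C(M)$ with $|\{S_*f>k\}|>|M|-1/k$. It is open, because membership is witnessed by finitely many $S_\lambda$, each of which is continuous on $L^2$. It is also dense. Indeed, if $f_0$ is smooth, then $S_*f_0$ is bounded, so $f_0+b_K\in\mathscr O_k$ for large $K$.

By Baire's theorem, $\bigcap_k\mathscr O_k$ is residual. Its elements satisfy $S_*f=\infty$ a.e. Since the spectrum is discrete, this is \eqref{e:div}.
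\end{proof}

\section{Proof of Theorem \ref{th2}}\label{s5}

Embed a closed surface $M$ of genus two in $\RR^3\subset\RR^n$, inside the unit ball, and give it a hyperbolic metric. A small tubular neighbourhood $\mathcal N$ is diffeomorphic to $M\times\{y\in\RR^{n-2}:|y|<3\}$. Choose $a$ so that, for $|y|\le2$, its quadratic form on covectors $(\xi,\eta)$ is $(1+|y|^2)|\xi|_M^2+|\eta|^2$. Let $\varrho$ be the density of Lebesgue measure with respect to the product measure on $\mathcal N$. For $|y|<2$, the operator $\varrho^{1/2}\cL\varrho^{-1/2}$ differs by a bounded function from
\[
\cL_0=-\Delta_y-(1+|y|^2)\Delta_M .
\]

Let $h_k$ be the normalized Hermite functions. Put $k=\lfloor\lambda/(2n)\rfloor$ and
\[
\mathbf h_\mu(y)=\prod_{i=1}^{n-2}\mu^{1/4}h_k(\mu^{1/2}y_i),\qquad E(\mu)=\mu^2+(n-2)(2k+1)\mu .
\]
If $-\Delta_Me_j=\mu_j^2e_j$ with $\mu_j>0$, then $\cL_0(e_j\mathbf h_{\mu_j})=E(\mu_j)e_j\mathbf h_{\mu_j}$. We use the following standard facts, which hold for $|\mu-\lambda|\le1$ (see \cite[Sections 1.1 and 1.5]{Th}).
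\begin{itemize}
\item[(a)] On $\{|y|\ge1\}$, which lies beyond the turning points, $\mathbf h_\mu$ and $\nabla\mathbf h_\mu$ are exponentially small in $\lambda$.
\item[(b)] $\|\partial_\mu\mathbf h_\mu\|_2\le Ck/\mu\le C$, by the recurrence relations.
\item[(c)] $\|\mathbf h_\mu\|_p\le C_p$ for $2\le p<4$, because $\|h_k\|_p\le C_pk^{1/(2p)-1/4}$.
\item[(d)] For $|x|\le\frac34\sqrt{2k+1}$ we have $h_k(x)=(2/\pi)^{1/2}(2k+1-x^2)^{-1/4}(\cos\vartheta_k(x)+o(1))$, where $\vartheta_k'(x)=(2k+1-x^2)^{1/2}$.
\end{itemize}
Let $\chi_1\in C_c^\infty(\{|y|<2\})$ equal $1$ for $|y|\le1$, and let $\{e_j\}$ be an orthonormal eigenbasis. For $f\in L^2(M)$ define
\[
\mathcal If=\varrho^{-1/2}\chi_1\sum_{|\mu_j-\lambda|\le1}\langle f,e_j\rangle e_j\mathbf h_{\mu_j},\qquad\mathcal I_0f=\varrho^{-1/2}\chi_1f\,\mathbf h_\lambda .
\]
Take $f_\nu$ and $f^\flat$ from Proposition \ref{prop:fill}, with $T\ge Q^4$. By (b) and \eqref{f1},
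\[
\sum_\nu\|\mathcal If_\nu-\mathcal I_0f_\nu\|_2\le C\sum_\nu\big\|(\sqrt{-\Delta_M}-\lambda)f_\nu\big\|_2\le\frac{CQ^2LK^{1/2}}T\le K^{-2}.
\]
By (a) and the bound $|E(\mu)-E(\lambda_\nu)|\le C|\mu^2-\lambda_\nu^2|$,
\[
\|(\cL-E(\lambda_\nu))\mathcal If_\nu\|_2\le C\|(\Delta_M+\lambda_\nu^2)f_\nu\|_2+C\|f_\nu\|_2 .
\]
We apply Lemma \ref{lem:spec} to $\mathcal I_0f^\flat$ and the functions $\mathcal If_\nu$, with $E_\nu=E(\lambda_\nu)$ and $\mathsf g=2\lambda L/T$. For large $\lambda$ this gives
\[
\Big\|\max_q\Big|\Pi_q\mathcal I_0f^\flat-\sum_{\nu\le q}\mathcal I_0f_\nu\Big|\Big\|_2\le CK^{3/4}.
\]

Let $\mathcal O=M\times\{y:\max_i|y_i|<1/(2\sqrt n)\}$. By (d), for large $\lambda$ we have $|\mathbf h_\lambda|\ge K^{-1/8}$ on $\mathcal O$, outside a set whose measure tends to $0$ as $K\to\infty$. Together with \eqref{f3}, this shows that $S_*(\cL)\mathcal I_0f^\flat\ge cK^{7/8}$ on $\mathcal O$ outside such a set. By (c) and \eqref{f2}, $\|\mathcal I_0f^\flat\|_p\le C_pK^{1/2}$.

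Thus the functions $K^{-3/4}\mathcal I_0f^\flat$ tend to $0$ in $L^p(\mathcal N)$, while their maximal functions tend to $\infty$ in measure on $\mathcal O$. For $f_0\in C_c^\infty(\mathcal N)$, elliptic regularity shows that $S_*(\cL)f_0$ is bounded on $\mathcal O$. The category argument of Section \ref{s4}, applied in $L^p(\mathcal N)$, completes the proof. \qed

\end{document}
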